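\documentclass[11pt]{llncs}

\usepackage{amssymb,amsmath}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\ee}{{\mathbf e}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{On the Distribution of Class Groups of\\ Artin-Schreier Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We determine the limiting distribution of the $p$-part of the class group of a cyclic degree $p$ extension $K$ of $\F_q(t)$, where $p$ is the characteristic, $q$ is fixed and the genus tends to infinity. If $\sigma$ generates the Galois group, then $(1-\sigma)\Cl(K)[p^\infty]$ obeys the Cohen-Lenstra law for $\Z_p[\zeta_p]$-modules. This establishes the wildly ramified analogue of Gerth's conjecture, for every $q$, and we prove the corresponding statements for real and imaginary ideal class groups. In particular, we obtain the joint distribution of the $4$-rank, the $8$-rank and all higher $2$-power ranks for hyperelliptic Jacobians over any fixed binary field. The proof presents the class group by a matrix whose $l$-fold differences with respect to the Artin-Schreier equation are governed by Frobenius elements in covers of bounded degree.
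\end{abstract}

%--------------------------------------

\section{Introduction}\label{sec:intro}

Let $q$ be a power of a prime $p$ and let $F=\F_q(t)$. An {\em Artin-Schreier field} is a cyclic extension $K/F$ of degree $p$ with constant field $\F_q$, that is, the function field of a curve $y^p-y=f(t)$. We write $\Cl(K)$ for its group of degree zero divisor classes, and $\Cl(\mathcal{O}_K)$ for the ideal class group of the integral closure of $\F_q[t]$ in $K$. If $\sigma$ generates $\Gal(K/F)$, then both groups are killed by $1+\sigma+\cdots+\sigma^{p-1}$. Their $p$-parts are therefore modules over
\[
R=\Z_p[\zeta],
\]
with $\sigma$ acting as a primitive $p$-th root of unity $\zeta$. This is a discrete valuation ring with uniformiser $\pi=\zeta-1$. A finite $R$-module $\mathcal{C}$ is determined by the dimensions of the quotients $\pi^{l}\mathcal{C}/\pi^{l+1}\mathcal{C}$, so the choice of $\sigma$ is immaterial. Gauss's genus theory carries over to this setting and expresses the dimension of $\mathcal{C}/\pi\mathcal{C}$ in terms of the number of ramified places~\cite{HuLi}. What remains is to find the distribution of $\pi\mathcal{C}$ as $K$ varies.

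For cyclic number fields of prime degree the answer was conjectured by Gerth~\cite{Gerth84,Gerth87a,Gerth87b}, who proposed that the heuristics of Cohen and Lenstra~\cite{CL} apply to $\pi\mathcal{C}$. In 2007 Fouvry and Kl\"uners confirmed the prediction for $4$-ranks of quadratic fields~\cite{FK}. In 2017 Smith proved the whole conjecture for imaginary quadratic fields~\cite{Smith17}. Koymans and Pagano then treated odd prime degree under the generalised Riemann hypothesis~\cite{KP}, and Smith later removed this assumption~\cite{Smith22}. Over function fields there is a large literature on primes other than the characteristic, including the work of Friedman and Washington~\cite{FW} and of Ellenberg, Venkatesh and Westerland~\cite{EVW}. For results of Gerth's type in tame extensions, see Wittmann~\cite{Wittmann}, Y.~Liu~\cite{Liu}, and Gorokhovsky and M.~Liu~\cite{GL}.

Much less is known at the characteristic, a case which Ellenberg's recent survey describes as {\em ``mostly mysterious''}~\cite{Ellenberg}. Cais, Ellenberg and Zureick-Brown have proposed a model based on random Dieudonn\'e modules~\cite{CEZB}. For Artin-Schreier fields, Hu and Li gave a R\'edei matrix which computes the rank of $\pi\mathcal{C}$~\cite{HuLi}; see also~\cite{BHJ,BJ} for further R\'edei matrices and related densities. More recently, Yoo and Lee constructed infinite families with prescribed ranks~\cite{YooLee}. As far as we know, the distribution of the module $\pi\mathcal{C}$ has not been determined for any $q$.

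Here we determine it for all $q$. Let $\mathcal{F}_g$ be the set of Artin-Schreier fields of genus $g$ in a fixed separable closure of $F$. All limits are taken over those $g$ for which $p-1$ divides $2g$, since otherwise $\mathcal{F}_g$ is empty. For $u\in\{0,1\}$, the Cohen-Lenstra probability measure on isomorphism classes of finite $R$-modules is
\[
\mu_u(A)=\frac{1}{|A|^u\,|\Aut_R(A)|}\prod_{i>u}(1-p^{-i}).
\]

\begin{theorem}\label{thm:main}
For every $q$ and every finite $R$-module $A$,
\[
\lim_{g\to\infty}\frac{\#\{K\in\mathcal{F}_g \mid (1-\sigma)\Cl(K)[p^\infty]\cong A\}}{\#\mathcal{F}_g}=\mu_0(A).
\]
\end{theorem}

\begin{theorem}\label{thm:ideal}
Restrict $\mathcal{F}_g$ to the fields in which the infinite place is ramified, or to those in which it is inert, or to those in which it is split. As $g\to\infty$, the proportion of these fields for which $(1-\sigma)\Cl(\mathcal{O}_K)[p^\infty]\cong A$ tends to $\mu_0(A)$ in the first two cases and to $\mu_1(A)$ in the third.
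\end{theorem}

For $p=2$, Theorem~\ref{thm:main} gives the distribution of $2J(\F_q)[2^\infty]$, where $J$ is the Jacobian of a random separable double cover of the line. For example, the proportion of covers for which $J$ has no rational point of order $4$ tends to $\prod_{i\ge1}(1-2^{-i})=0.2887\ldots$.

The proof starts by fixing the poles of $f$ and bounding their orders. We construct one matrix over a group ring which specialises to a presentation of the class group for all such $f$. Each differencing with respect to $f$ gains a factor of $\pi$, so that $l$ differences turn the $l$-th $\pi$-adic digit of the presentation into a multilinear form. For suitable directions this form is the value of a function at a Frobenius element, in a cover of bounded degree which is ramified at only two places. The Riemann hypothesis for curves then shows that enough digits are equidistributed to determine the law of the cokernel.

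Two ingredients have well-known antecedents. Presentations of class groups by higher R\'edei matrices over group rings appear in arithmetic topology~\cite{Morishita}. The principle that iterated differences of the higher Artin pairings are Frobenius symbols in a governing field is due to Smith~\cite{Smith17}. Over number fields it applies only to configurations satisfying many lower-order conditions, and these require substantial combinatorial arguments. In characteristic $p$ there are no obstructions to lifting cocycles, and many fields share the same ramified places. As a result we can replace those arguments by the Cauchy-Schwarz inequality.

In~\S\ref{sec:presentation} we construct the presentation and compute its differences. In~\S\ref{sec:equi} we prove the equidistribution estimates, and in~\S\ref{sec:proofs} we deduce both theorems. We conclude in~\S\ref{sec:final} with some open problems. We take for granted the basic theory of Artin-Schreier extensions, as in~\cite{Stichtenoth}.

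%--------------------------------------

\section{A Presentation of the Class Group}\label{sec:presentation}

In this section we attach to each Artin-Schreier field a matrix whose cokernel is $\pi\mathcal{C}$, to any fixed precision. We begin with some notation.

\subsection{Artin-Schreier characters}\label{sec:characters}

Let $G$ be the absolute Galois group of $F$. A {\em character} is a continuous homomorphism to the additive group $\F_p$. Every character of $G$ has the form $\chi_f(\gamma)=\gamma(y)-y$, where $y^p-y=f\in F$.

For a place $P$ put $|P|=q^{\deg P}$. A {\em marking} of $P$ consists of a decomposition group $D_P\subset G$, its inertia subgroup $I_P$, and a lift $\varphi_P\in D_P$ of Frobenius. If $f$ is regular at $P$, then $\chi_f(\varphi_P)=\Tr f(P)$, where $\Tr$ is the absolute trace. The everywhere unramified characters are the multiples of the character $\nu$ with $\nu(\varphi_P)=\deg P$. If $\fa=\sum a_PP$ is a divisor with coefficients in $\F_p$, supported where $\chi$ is unramified, we put $\chi(\fa)=\sum a_P\chi(\varphi_P)$.

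Let $V_P$ be the group of characters of $D_P$ modulo the unramified ones. The image of $\chi$ in $V_P$ is its {\em polar part} at $P$. The {\em order} $d_P$ of this polar part is the least pole order of an $f$ which represents it, and is either zero or prime to $p$. There are $|P|^{d-\lfloor d/p\rfloor}$ polar parts of order at most $d$. Partial fractions give an exact sequence
\begin{equation}\label{eq:partial}
0\longrightarrow \F_p\,\nu\longrightarrow\Hom(G,\F_p)\longrightarrow\bigoplus_P V_P\longrightarrow 0 .
\end{equation}
Hence if $p\nmid\deg P$, there is a unique character with any given restriction to $D_P$ and any given polar parts, almost all zero, at the other places.

A ramified character $\chi$ cuts out an Artin-Schreier field of genus $(p-1)(n-2)/2$, where
\[
n=\sum_{d_P>0}(d_P+1)\deg P
\]
is its {\em conductor degree}. Each such field arises from exactly $p-1$ characters.

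All cocycles below are continuous $1$-cocycles. Since $G$ and $D_P$ are absolute Galois groups of fields of characteristic $p$, they have $p$-cohomological dimension at most one~\cite[II, \S2.2]{Serre}. Thus {\em their cocycles lift along every surjection of finite $p$-primary modules}. When $I_P$ acts trivially on a finite module, we call a cocycle {\em unramified at $P$} if it vanishes on $I_P$. In that case there is exactly one unramified cocycle on $D_P$ with any given value at $\varphi_P$.

\subsection{A R\'edei matrix over the group ring}\label{sec:matrix}

Fix a precision $k\ge1$, a set $S=\{P_0,\ldots,P_m\}$ of marked places with $p\nmid\deg P_0$, and integers $d_0,\ldots,d_m\ge1$. We write $D_i$, $I_i$, $\varphi_i$ for the marking of $P_i$. Let $\V$ be the finite group of characters which are unramified outside $S$ and have order at most $d_i$ at $P_i$. Let $\Gamma$ be the quotient of $G$ by their common kernel, and put
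\[
\Lambda=(\Z/p^{k+1}\Z)[\Gamma].
\]
This is a finite commutative local ring with residue field $\F_p$, and $G$ acts on every $\Lambda$-module through $\Gamma$.

For $1\le i\le m$ we choose a cocycle $\varepsilon_i:D_i\to\Lambda$ such that
\begin{equation}\label{eq:eps}
\varepsilon_i(\varphi_i)=1,\qquad \varepsilon_i\ \text{becomes unramified in}\ \Lambda/(\gamma-1\mid\gamma\in I_i).
\end{equation}
To obtain one, take the unramified cocycle with values in this quotient which sends $\varphi_i$ to $1$, lift it to $\Lambda$, and divide by its value at $\varphi_i$, which is a unit.

\begin{lemma}\label{lem:solve}
Let $W$ be a finite $\Lambda$-module and let $w\in W^m$. There is exactly one pair $(c,v)$, with $c:G\to W$ a cocycle unramified outside $S$ and $v\in W^m$, such that
\begin{equation}\label{eq:system}
c|_{D_0}=0,\qquad c(\gamma)=(\gamma-1)w_i+\varepsilon_i(\gamma)v_i\quad\text{for }\gamma\in D_i,\ 1\le i\le m.
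\end{equation}
\end{lemma}

\begin{proof}
We use induction on $|W|$, the case $W=0$ being trivial. Choose a simple submodule $W_0\cong\F_p$. The group $G$ acts trivially on $W_0$, and $\varepsilon_i$ acts on it as the unramified character taking the value $1$ at $\varphi_i$.

For uniqueness we may assume $w=0$. By induction $c$ and $v$ take values in $W_0$, so $c$ is an everywhere unramified character. Since $c(\varphi_0)=0$ and $p\nmid\deg P_0$, we get $c=0$, and then $v=0$.

For existence, take the solution in $W/W_0$ and lift it to a cocycle $c:G\to W$ and a vector $v\in W^m$. For $P\in S$ let $\delta_P$ be the difference between the two sides of the relevant equation in~(\ref{eq:system}). For $P\notin S$ let $\delta_P$ be $c|_{D_P}$ minus the unramified cocycle with the same value at $\varphi_P$. Each $\delta_P$ is a cocycle with values in $W_0$, hence a character of $D_P$, and almost all of them are zero.

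By~(\ref{eq:partial}) there is a character of $G$ which equals $\delta_{P_0}$ on $D_0$ and has the same polar part as $\delta_P$ at every other place. Subtract it from $c$. The new cocycle vanishes on $D_0$ and is unramified outside $S$. The remaining discrepancy on $D_i$ is an unramified character, which we remove by adding an element of $W_0$ to $v_i$. \qed
\end{proof}

Evaluating~(\ref{eq:system}) at $\varphi_i$ gives
\begin{equation}\label{eq:v}
v_i=c(\varphi_i)-(\varphi_i-1)w_i .
\end{equation}
We treat divisor and ideal class groups together by means of a parameter $u\in\{0,1\}$. If $u=1$ we assume that $\infty\notin S$, put $P_{m+1}=\infty$ and $w_{m+1}=0$, and append to $v$ the coordinate $v_{m+1}$ defined by~(\ref{eq:v}).

By uniqueness, $(c,v)$ is additive in $w$ and compatible with maps of $\Lambda$-modules. There is therefore an $(m+u)\times m$ matrix $M$ over $\Lambda$ such that $v=Mw$ for every $W$. When $\Gamma$ acts trivially on $W$ the solution is $(0,0)$, so the entries of $M$ lie in the augmentation ideal.

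Each $\chi\in\V$ defines a ring homomorphism $\Lambda\to R/\pi^{k+1}$ by $\gamma\mapsto\zeta^{\chi(\gamma)}$. The image of $M$ is divisible by $\pi$, and we write it as $\pi Z(\chi)$. Thus $Z(\chi)$ is a well-defined $(m+u)\times m$ matrix over $R/\pi^k$.

\subsection{Reducing the class group problem to a matrix problem}

By the cokernel of a matrix we mean the module of row vectors modulo the span of its rows.

\begin{lemma}\label{lem:class}
Let $\chi\in\V$ be ramified at every place of $S$, and let $K$ be the corresponding field. If $u=0$ put $\mathcal{C}=\Cl(K)[p^\infty]$. If $u=1$ assume that $\infty$ splits in $K$ and put $\mathcal{C}=\Cl(\mathcal{O}_K)[p^\infty]$. Then
\[
\pi\mathcal{C}/\pi^{k+1}\mathcal{C}\cong\coker Z(\chi).
\]
\end{lemma}

\begin{proof}
Let $\rho:X\to\PP^1$ be the cover of smooth projective curves over $\F_q$ given by $K/F$. Let $\iota:U\to\PP^1$ be the inclusion of the complement of $S$, and put $\T=\Q_p/\Z_p$. As $\rho$ is totally ramified over $S$, there is an exact sequence of \'etale sheaves
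\[
0\longrightarrow\T\longrightarrow\rho_*\T\longrightarrow \iota_!\mathcal{W}\longrightarrow0,
\]
where $\mathcal{W}=R\otimes_{\Z_p}\T$, with $\gamma\in G$ acting as $\zeta^{\chi(\gamma)}$. The Artin-Schreier sequence gives $H^2(\PP^1,\F_p)=0$, and so $H^2(\PP^1,\T)=0$. By unramified class field theory $H^1(X,\T)=\Hom(\Pic X,\T)$, and the image of $H^1(\PP^1,\T)$ consists of the homomorphisms which factor through the degree. Hence
\[
H^1(\PP^1,\iota_!\mathcal{W})\cong\Hom(\Cl(K),\T),
\]
compatibly with the Galois action.

The group on the left classifies $\mathcal{W}$-torsors on $U$ together with a point over the henselisation of $F$ at each $P_i$ (see~\cite[II, \S2]{Milne}). In other words, it consists of the tuples $(c,w_0,\ldots,w_m)$, where $c:G\to\mathcal{W}$ is a cocycle unramified outside $S$ and $c(\gamma)=(\gamma-1)w_i$ on $D_i$, modulo the tuples $(\gamma\mapsto(\gamma-1)x,\,x,\ldots,x)$. Each class has a unique representative with $w_0=0$. By Lemma~\ref{lem:solve}, the $\pi^{k+1}$-torsion of this group is therefore the kernel of the first $m$ rows of $\pi Z(\chi)$ on $\mathcal{W}[\pi^{k+1}]^m\cong(R/\pi^{k+1})^m$.

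Suppose that $u=1$. The last row imposes the condition $c(\varphi_\infty)=0$, which says that the class has trivial restriction to the point $\infty$. The class of $\alpha\in\Hom(\Pic X,\T)$ has this property precisely when $\alpha$ takes the same value at all the places above $\infty$. These places have degree one, so such a class contains exactly one $\alpha$ which vanishes on them. The last row thus cuts out $\Hom(\Cl(\mathcal{O}_K),\T)$.

In both cases the kernel of $\pi Z(\chi)$ is dual to $\mathcal{C}/\pi^{k+1}\mathcal{C}$. It is also dual to $\coker(\pi Z(\chi))$. Duality preserves the isomorphism class of a finite $R$-module, so $\mathcal{C}/\pi^{k+1}\mathcal{C}\cong\coker(\pi Z(\chi))$. Multiplying by $\pi$ gives the result. \qed
\end{proof}

\subsection{Computing the differences of $Z$}

Put $\Delta_\psi Z(\chi)=Z(\chi+\psi)-Z(\chi)$. Given $\psi_1,\ldots,\psi_l\in\V$, we make
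\[
\Lambda_l=\F_p[X_1,\ldots,X_l]/(X_1^2,\ldots,X_l^2)
\]
into a $\Lambda$-algebra by $\gamma\mapsto\prod_a(1+\psi_a(\gamma)X_a)$. Let $M^{\psi}$ be the image of $M$ in $\Lambda_l$. We use square brackets to extract coefficients.

\begin{lemma}\label{lem:diff}
For $1\le l\le k$ and all $\chi\in\V$,
\[
\Delta_{\psi_1}\cdots\Delta_{\psi_l}Z(\chi)\equiv\pi^{l-1}\,[X_1\cdots X_l]\,M^{\psi}\pmod{\pi^l}.
\]
\end{lemma}

\begin{proof}
For $\gamma\in\Gamma$, the $l$-fold difference of $\chi\mapsto\zeta^{\chi(\gamma)}$ is
\[
\zeta^{\chi(\gamma)}\prod_a(\zeta^{\psi_a(\gamma)}-1)\equiv\pi^l\prod_a\psi_a(\gamma)\pmod{\pi^{l+1}}.
\]
The last product is the coefficient of $X_1\cdots X_l$ in the image of $\gamma$. Now extend linearly and divide by $\pi$. \qed
\end{proof}

For $1\le j\le m$, let $\chi^{(j)}$ be the character which has the same polar part as $\chi$ at $P_j$, is unramified elsewhere, and vanishes on $D_0$. Take $l=1$ and $\psi_1=\chi$, and let $w\in\Lambda_1^m$ be the $j$-th unit vector. Then $c=\chi^{(j)}X_1$ solves~(\ref{eq:system}). Since $Z(0)=0$, Lemma~\ref{lem:diff} and~(\ref{eq:v}) give
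\begin{equation}\label{eq:redei}
Z(\chi)_{ij}\equiv\chi^{(j)}(\varphi_i)-\delta_{ij}\,\chi(\varphi_i)\pmod\pi,
\end{equation}
where $\delta_{ij}$ is the Kronecker delta. This is a version of the R\'edei matrix of~\cite{HuLi}.

\subsubsection{Example: $y^2+y=\alpha t+\beta/t+\kappa$.}
Let $p=2$ and $\alpha,\beta,\kappa\in\F_q$ with $\alpha\beta\ne0$. Take $u=0$, $P_0=\infty$ and $P_1=(t)$. Then $Z$ has a single entry, which by~(\ref{eq:redei}) is $\Tr\kappa$ modulo $2$. The number of points on this elliptic curve is therefore divisible by $4$ exactly when $\Tr\kappa=0$, in agreement with the familiar congruence for binary Kloosterman sums.

%--------------------------------------

\section{Equidistribution of the Digits of $Z$}\label{sec:equi}

In this section we let $S$ and $\chi$ vary. We describe the probability space in~\S\ref{sec:types}, and treat the first digit in~\S\ref{sec:first} and the higher digits in~\S\ref{sec:higher}. Implied constants depend only on $q$ and $k$, and the conductor degree $n$ is assumed to be large.

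\subsection{Random characters of a given type}\label{sec:types}

Fix a reference marking of every place. The {\em type} of $\chi$ consists of its restriction to $D_\infty$ and the multiset of pairs $(\deg P,d_P)$, with $P$ running over its finite ramified places. The type determines $n$. Put
\[
L=(\log n)^5,\qquad \eta=n\,q^{-L/2}.
\]
A place is {\em big} if its degree is at least $L$, and {\em small} otherwise. A type is {\em typical} if it has
\begin{enumerate}
\item[(T1)] at most $(\log n)^2$ ramified places;
\item[(T2)] at most $(\log\log n)^2$ small ramified places;
\item[(T3)] at least $(\log n)^{1/2}$ big ramified places of degree prime to $p$.
\end{enumerate}

Fix a typical type $\tau$ and $u\in\{0,1\}$, where $u=1$ is allowed only if $\tau$ is trivial on $D_\infty$. Number the ramified places so that $P_0$ is big and of degree prime to $p$, the places $P_1,\ldots,P_s$ are small, and $P_{s+1},\ldots,P_m$ are big. If $\infty$ is ramified then it is one of $P_1,\ldots,P_s$. Rows and columns are called big or small accordingly; row $m+1$, if present, is small. We make the following random choices.
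\begin{enumerate}
\item The finite places $P_i$ are chosen uniformly among tuples of distinct places of the prescribed degrees.
\item Each is marked by conjugating its reference marking by an independent Haar random element of $G$. The cocycles $\varepsilon_i$ are chosen for the reference markings and transported by the same conjugations.
\item The polar parts at the finite $P_i$ are chosen independently and uniformly, of order exactly $d_i$ if $P_i$ is small and of order at most $d_i$ if $P_i$ is big.
\end{enumerate}
Together with the prescribed restriction to $D_\infty$, these choices determine $\chi\in\V$ and a random matrix $Z=Z(\chi)$. All the orders are exact with probability $1-\mathcal{O}(\eta)$. Conditioned on this event, $\chi$ is uniform among the characters of type $\tau$.

For a big place $P_j$, including $P_0$, regarded as a monic irreducible polynomial, put
\[
\Psi_j=\{\chi_{b/P_j}\mid b\in\F_q[t],\ \deg b<\deg P_j\}\subset\V.
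\]
This group has order $|P_j|$. Its elements vanish on $D_\infty$, and the non-zero ones are ramified exactly at $P_j$, with order $1$. Given the marked places, the law of $\chi$ is invariant under translation by $\Psi_j$.

We use Chebotarev's theorem in the following form, which is a consequence of Weil's theorem~\cite[Prop.~6.4.8]{FJ}. Let $N/F$ be a Galois extension with group $H$ and genus $g_N$, and let $H_0$ be the subgroup fixing the constants of $N$. Take a uniformly random unramified place of degree $d$ with a random marking. Then its Frobenius in $H$ is within total variation distance $\mathcal{O}_{|H|}((g_N+1)q^{-d/2})$ of the uniform distribution on a coset of $H_0$. Excluding $m$ places changes the distribution by $\mathcal{O}(md\,q^{-d})$, and so we have the following.

\begin{lemma}\label{lem:cheb}
Let $P_i$ be big, and condition on the other marked places. Suppose that $N$ does not depend on $P_i$ or its marking, that it is unramified outside $S\setminus\{P_i\}$, and that $|H|=\mathcal{O}(1)$ and $g_N=\mathcal{O}(n)$. Then the image of $\varphi_i$ in $H$ is within total variation distance $\mathcal{O}(\eta)$ of the uniform distribution on a coset of $H_0$.
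\end{lemma}

Finally, fix a non-trivial homomorphism $\ee:\F_p\to\mathbb{C}^\times$. For $(m+u)\times m$ matrices over $\F_p$ put $\langle\lambda,E\rangle=\sum\lambda_{ij}E_{ij}$.

\subsection{The first digit}\label{sec:first}

\begin{proposition}\label{prop:first}
If $\lambda$ has a non-zero entry in a big row or in a big column, then
\[
\E\,\ee(\langle\lambda,Z\bmod\pi\rangle)=\mathcal{O}(\eta).
\]
\end{proposition}

\begin{proof}
Write $\Theta(\chi)=\langle\lambda,Z(\chi)\bmod\pi\rangle$. By~(\ref{eq:redei}) this is additive in $\chi$.

Let $P_j$ be a big place, possibly $P_0$. Let $\fa$ be a non-zero divisor with coefficients in $\F_p$ and of degree $0$ in $\F_p$, which is supported on $(S\cup\{\infty\})\setminus\{P_j\}$ and does not depend on $P_j$. We claim that the proposition holds if
\begin{equation}\label{eq:claim}
\Theta(\psi)=\psi(\fa)\quad\text{for all }\psi\in\Psi_j .
\end{equation}
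Indeed, $\fa$ lifts to an integral divisor of degree zero, so it is the reduction of the divisor of some $h\in F^\times$. The differential $dh/h$ is non-zero, and its poles are simple and form the support of $\fa$. It therefore has at most $n$ zeros, and with probability $1-\mathcal{O}(\eta)$ the place $P_j$ is not one of them. The residue theorem gives
\[
\chi_{b/P_j}(\fa)=-\Tr\Res_{P_j}\Big(\frac{b}{P_j}\,\frac{dh}{h}\Big).
\]
If $P_j$ is not a zero of $dh/h$, then this residue runs over the whole residue field as $b$ varies. Hence $\Theta$ is non-trivial on $\Psi_j$, and the average of $\ee(\Theta(\chi))$ over the polar parts is zero. This proves the claim. There are now three cases.

\smallskip
{\em Case 1: $\lambda_{ii}\ne0$ for some finite place $P_i$.} For $\psi\in\Psi_0$ all the $\psi^{(j)}$ vanish, and $\psi(\varphi_\infty)=0$. By~(\ref{eq:redei}), condition~(\ref{eq:claim}) holds for $P_0$ with
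\[
\fa=-\sum_{P_i\ne\infty}\lambda_{ii}\big(P_i-(\deg P_i)\,\infty\big).
\]

{\em Case 2: Case 1 does not apply, and some big column $j$ of $\lambda$ is non-zero.} Put $\fa=aP_0+\sum_{i\ne j}\lambda_{ij}P_i$, with $a\in\F_p$ chosen so that $\fa$ has degree zero. Let $\psi\in\Psi_j$. Then~(\ref{eq:redei}) gives $\Theta(\psi)=\psi^{(j)}(\fa)$, because $\psi^{(j)}(\varphi_0)=\psi(\varphi_\infty)=0$. Since $\psi-\psi^{(j)}$ is a multiple of $\nu$, this equals $\psi(\fa)$, and~(\ref{eq:claim}) holds.

\smallskip
{\em Case 3: neither of the above applies.} Then $\lambda$ is supported in the small columns, and some big row $i$ is non-zero. Condition on the marked places other than $P_i$ and on the polar parts at the small places. This fixes $\chi^{(1)},\ldots,\chi^{(s)}$, while $\chi(\varphi_\infty)$ is fixed by $\tau$. By~(\ref{eq:redei}),
\[
\Theta(\chi)=\xi(\varphi_i)+\text{constant},\qquad\text{where }\ \xi=\sum_{j=1}^s\lambda_{ij}\chi^{(j)}.
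\]
The polar parts at the small places are non-zero, so $\xi$ is ramified. Its conductor degree is at most $n$. Lemma~\ref{lem:cheb} applies with $H=H_0=\F_p$ and completes the proof. \qed
\end{proof}

\subsection{The higher digits}\label{sec:higher}

The following estimate is the heart of the argument.

\begin{proposition}\label{prop:higher}
Let $2\le l\le k$, and let $\omega$ be a homomorphism from the additive group of $(m+u)\times m$ matrices over $R/\pi^l$ to $\mathbb{C}^\times$. Define $\lambda$ by $\omega(\pi^{l-1}E)=\ee(\langle\lambda,E\rangle)$. If $\lambda_{ij}\ne0$ for some distinct big indices $i$ and $j$, then
\[
\E\,\omega(Z\bmod\pi^l)=\mathcal{O}\big(\eta^{1/2^l}\big).
\]
\end{proposition}

\begin{proof}
{\em Step 1: differencing.} Let $\Psi_0'=\{\psi\in\Psi_0\mid\psi(\varphi_j)=0\}$, which has index at most $p$ in $\Psi_0$. Fix the marked places and write $\E_\chi$ for the average over the polar parts. Let $\psi_1,\ldots,\psi_{l-1}\in\Psi_0'$ and $\psi_l\in\Psi_j$ be uniform and independent.

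If the law of $\chi$ is invariant under a subgroup $\Psi$, then for any function $\vartheta$ the Cauchy-Schwarz inequality gives
\[
|\E_\chi\vartheta(\chi)|^2\le\E_{\psi\in\Psi}\,\E_\chi\,\vartheta(\chi+\psi)\overline{\vartheta(\chi)}.
\]
Applying this $l$ times and using Lemma~\ref{lem:diff}, we obtain
\begin{equation}\label{eq:weyl}
|\E_\chi\,\omega(Z(\chi))|^{2^l}\le\E_{\psi_1,\ldots,\psi_l}\,\ee(B),\qquad B=\langle\lambda,[X_1\cdots X_l]M^\psi\rangle .
\end{equation}
By H\"older's inequality, it suffices to show that the right hand side has mean $\mathcal{O}(\eta)$ over the marked places.

The groups $\Psi_0'$ and $\Psi_j$ do not depend on $P_i$. We may therefore fix $\psi_1,\ldots,\psi_l$ and all the marked places except $P_i$, and average over $P_i$ and its marking. At a cost of $\mathcal{O}(q^{-L})$ we may also assume that $\psi_1,\ldots,\psi_{l-1}$ are linearly independent and that $\psi_l\ne0$.

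\smallskip
{\em Step 2: the columns of $M^\psi$.} Column $j'$ is found by solving~(\ref{eq:system}) in $\Lambda_l$, with $w$ the $j'$-th unit vector. Suppose first that $j'\ne j$. Then $I_{j'}$ acts trivially on $\Lambda_l$. By~(\ref{eq:eps}), the cocycles $\gamma-1$ and $\varepsilon_{j'}(\gamma)(\varphi_{j'}-1)$ on $D_{j'}$ are both unramified. They agree at $\varphi_{j'}$, so they are equal. The solution therefore has $c=0$, and the only possibly non-zero entry of column $j'$ is the diagonal entry $1-\varphi_{j'}$.

Now consider column $j$. By the definition of $\Psi_0'$, the group $D_j$ acts trivially on $\Lambda_l/(X_l)=\Lambda_{l-1}$. The solution therefore vanishes modulo $X_l$. Since $X_l\Lambda_l\cong\Lambda_{l-1}$, we may write $c=X_lc'$ and $v=X_lv'$, where $c':G\to\Lambda_{l-1}$ is a cocycle.

The module $\Lambda_{l-1}$ is ramified only at $P_0$, so by~(\ref{eq:eps}) each of $\varepsilon_1,\ldots,\varepsilon_m$ becomes unramified in it. Moreover, for $\gamma\in D_j$ the image of $\gamma-1$ in $\Lambda_l$ is $\psi_l(\gamma)X_l$. Hence~(\ref{eq:system}) shows that
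\begin{equation}\label{eq:governing}
c'|_{D_0}=0,\qquad c'|_{I_j}=\psi_l|_{I_j},\qquad c'\text{ is unramified outside }\{P_0,P_j\}.
\end{equation}
These conditions determine $c'$, by the uniqueness in Lemma~\ref{lem:solve} applied to the set $\{P_0\}$. In particular, {\em $c'$ does not depend on $P_i$ or its marking}. By~(\ref{eq:v}), the only terms of $B$ which do are those in positions $(i,j)$ and $(i,i)$, and
\begin{equation}\label{eq:B}
B=\lambda_{ij}\,[X_1\cdots X_{l-1}]\,c'(\varphi_i)-\lambda_{ii}\prod_{a=1}^l\psi_a(\varphi_i)+\text{constant}.
\end{equation}

{\em Step 3: the governing extension.} Let $b\in\F_p^l$ act on $\Lambda_{l-1}$ as multiplication by $\prod_{a<l}(1+b_aX_a)$. Then
\[
\theta:G\longrightarrow\Lambda_{l-1}\rtimes\F_p^l,\qquad\gamma\longmapsto\big(c'(\gamma);\,\psi_1(\gamma),\ldots,\psi_l(\gamma)\big)
\]
is a homomorphism. Let $H$ be its image and $N$ the corresponding extension of $F$. We have $|H|=\mathcal{O}(1)$, and $N$ is unramified outside $\{P_0,P_j\}$.

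By~(\ref{eq:governing}), the kernel of $\theta$ on $I_0$ is the common kernel of $\psi_1,\ldots,\psi_{l-1}$, and its kernel on $I_j$ is that of $\psi_l$. Both inertia groups in $H$ are thus elementary abelian, and all their non-trivial characters have conductor exponent $2$. By the conductor-discriminant formula each different exponent is less than twice the ramification index. The Riemann-Hurwitz formula then gives $g_N=\mathcal{O}(n)$, so Lemma~\ref{lem:cheb} applies to $N$.

Let $e_1,\ldots,e_l$ be the standard basis of $\F_p^l$. The characters $\psi_1,\ldots,\psi_{l-1}$ remain linearly independent on $I_0$, so $\theta(I_0)$ contains $(0;e_a)$ for every $a<l$. Similarly, $\theta(I_j)$ contains $(1;e_l)$. Inertia groups lie in $H_0$, and the commutator of $(0;e_a)$ with either $(x;e_l)$ or $(x;0)$ is $(X_ax;0)$. As $l\ge2$, taking $l-1$ successive commutators shows that
\[
z=(X_1\cdots X_{l-1};\,0)\in H_0 .
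\]
By~(\ref{eq:B}), $B$ is a function of $\theta(\varphi_i)$, and multiplying $\theta(\varphi_i)$ on the left by $z$ increases it by $\lambda_{ij}\ne0$. Hence $\ee(B)$ has mean zero on every coset of $H_0$. By Lemma~\ref{lem:cheb} its mean over $P_i$ and its marking is $\mathcal{O}(\eta)$, as required. \qed
\end{proof}

%--------------------------------------

\section{The Distribution of the Class Group}\label{sec:proofs}

In this section we show that the two propositions determine the law of $\coker Z$, and that almost all characters have typical type. The theorems then follow.

\subsection{The cokernel of $Z$}

\begin{lemma}\label{lem:matrix}
As $n\to\infty$, and uniformly over typical types, the law of $\coker Z$ is within total variation distance $o(1)$ of the law of the cokernel of a uniformly random $(m-s+u)\times(m-s)$ matrix over $R/\pi^k$.
\end{lemma}

\begin{proof}
Choose disjoint sets $\mathcal{I},\mathcal{J}\subset\{s+1,\ldots,m\}$ of size $\lfloor(m-s)/2\rfloor$. By (T2) and (T3), $|\mathcal{I}|-s=|\mathcal{J}|-s\to\infty$. Let $\mathcal{E}_1$ be the group of matrices over $\F_p$ which vanish wherever a small row meets a small column. For $2\le l\le k$ let $\mathcal{E}_l$ be the group of matrices $\pi^{l-1}E$ over $R/\pi^l$ with $E$ supported on $\mathcal{I}\times\mathcal{J}$.

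Adding an independent uniform element of $\mathcal{E}_l$ to $Z\bmod\pi^l$ kills the Fourier coefficients of its law which are non-trivial on $\mathcal{E}_l$, and preserves the others. By Propositions~\ref{prop:first} and~\ref{prop:higher} and Fourier inversion, this changes the law in total variation by
\[
\mathcal{O}\big(p^{k(m+1)^2}\eta^{1/2^k}\big)=o(1),
\]
where we have used (T1) and $L=(\log n)^5$. We call this operation {\em smoothing at level $l$}.

Let $\mathcal{R}_l\subset\F_p^m$ consist of the reductions modulo $\pi$ of the column vectors $x$ with $Zx\equiv0\pmod{\pi^l}$. Define $\mathcal{L}_l\subset\F_p^{m+u}$ in the same way using row vectors $y$ with $yZ\equiv0\pmod{\pi^l}$. The following facts can be read off from the Smith normal form. Both sequences of spaces are decreasing. If $a_l=\dim\mathcal{R}_l$, then $\dim\mathcal{L}_l=a_l+u$, and $(a_1,\ldots,a_k)$ determines $\coker Z$. For $l\ge2$, the formula $yZx/\pi^{l-1}\bmod\pi$ defines a pairing on $\mathcal{L}_{l-1}\times\mathcal{R}_{l-1}$ whose right kernel is $\mathcal{R}_l$.

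First smooth at level $1$. The big rows are then independent and uniform, and so are the big columns. A given non-zero vector thus lies in $\mathcal{R}_1$, or in $\mathcal{L}_1$, with probability at most $p^{-(m-s)}$. Let $\Omega$ be the event that the coordinate projections
\[
\mathcal{L}_1\longrightarrow\F_p^{\mathcal{I}},\qquad\mathcal{R}_1\longrightarrow\F_p^{\mathcal{J}}
\]
are injective. By the union bound, $\Omega$ fails with probability at most $p^{s+u-|\mathcal{I}|}+p^{s-|\mathcal{J}|}=o(1)$.

On $\Omega$ the small columns are linearly independent modulo $\pi$. Conditioned on any linearly independent choice of them, the big columns are independent uniform vectors, and $a_1$ is the dimension of the right kernel of a uniform $(m-s+u)\times(m-s)$ matrix over $\F_p$. For the original $Z$, it follows that $\Omega$ has probability $1-o(1)$ and that $a_1$ has this law up to $o(1)$.

Now let $l\ge2$ and smooth $Z\bmod\pi^l$ at level $l$. This leaves $Z\bmod\pi^{l-1}$ unchanged, and adds $yEx$ to the pairing on $\mathcal{L}_{l-1}\times\mathcal{R}_{l-1}$. On $\Omega$ every pairing arises in this way from some $E$ supported on $\mathcal{I}\times\mathcal{J}$, so the new pairing is uniform. Hence on $\Omega$, and given $Z\bmod\pi^{l-1}$, the number $a_l$ is distributed as the dimension of the right kernel of a uniform $(a_{l-1}+u)\times a_{l-1}$ matrix over $\F_p$.

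By induction on $l$, the law of $(a_1,\ldots,a_k)$ is within $o(1)$ of the Markov chain with these transitions and the above initial law. The same argument, now allowing $E$ to be arbitrary, shows that a uniform $(m-s+u)\times(m-s)$ matrix over $R/\pi^k$ gives exactly this chain. \qed
\end{proof}

\subsection{Almost all characters have typical type}

Call $n$ {\em admissible} if $p$ is odd or $n$ is even. These are the values of $n$ which correspond to the genera in our theorems.

\begin{lemma}\label{lem:typical}
Let $n\to\infty$ through admissible values, and let $\chi$ be uniform among the characters of conductor degree $n$. Then the type of $\chi$ is typical with probability $1-o(1)$. Moreover, the probabilities that $\infty$ is ramified, inert and split are each bounded away from zero.
\end{lemma}

\begin{proof}
We begin with a known count (cf.~\cite{Lagemann}). Let $p\,q^nb_n$ be the number of characters of conductor degree $n$. By~(\ref{eq:partial}),
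\[
\sum_n b_nx^n=\prod_P\Big(1+\sum_{d\ge1,\ p\nmid d}\beta_P(d)\,x^{(d+1)\deg P}\Big),\qquad\beta_P(d)=\frac{1-|P|^{-1}}{|P|^{1+\lfloor d/p\rfloor}} .
\]
For $|x|\le q^{1/(4p)}$ the factor at $P$ is $1+|P|^{-1}\sum_{e=2}^px^{e\deg P}+\mathcal{O}(|P|^{-3/2})$. Comparing with the zeta function of $\PP^1$, we find that
\[
\sum_n b_nx^n=h(x)\prod_{e=2}^p(1-x^e)^{-1},
\]
where $h$ is holomorphic for $|x|<q^{1/(4p)}$ and $h(1)>0$. If $p$ is odd, the pole at $x=1$ has order $p-1$ and the other poles on the unit circle have smaller order. If $p=2$, the series is even. In both cases $b_n\sim Cn^{p-2}$ for admissible $n$, with $C>0$.

Define $b_n^P$ in the same way using characters unramified at $P$. Omitting the factor at $\infty$ from the product shows that $b_n^\infty\gg b_n$. Among the characters unramified at $\infty$, a proportion $1/p$ are split there and the rest are inert. The probability of order $1$ at $\infty$ is $\beta_\infty(1)b_{n-2}^\infty/b_n\gg1$. This proves the second assertion.

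In general, the probability that $\chi$ has order $d$ at $P$ is
\begin{equation}\label{eq:local}
\beta_P(d)\,b^P_{n-(d+1)\deg P}\big/b_n .
\end{equation}
Since $b^P_{n'}\le b_{n'}\ll b_n$ for $n'\le n$, the place $P$ ramifies with probability $\mathcal{O}(|P|^{-1})$. The expected numbers of ramified places and of small ramified places are therefore $\mathcal{O}(\log n)$ and $\mathcal{O}(\log\log n)$. By Markov's inequality, (T1) and (T2) hold with probability $1-o(1)$.

Let $\mathcal{P}$ be the set of places whose degree is prime to $p$ and lies between $L$ and $\sqrt n$. Let $Y$ be the number of $P\in\mathcal{P}$ at which $\chi$ has order $1$, and put $Y_0=\sum_{P\in\mathcal{P}}|P|^{-1}\gg\log n$. The preceding bound gives $b^P_{n'}=(1+\mathcal{O}(|P|^{-1}))b_{n'}$ for large admissible $n'$. Hence for $d=1$ the probability~(\ref{eq:local}) is $(1+o(1))|P|^{-1}$, uniformly for $P\in\mathcal{P}$. For distinct $P,Q\in\mathcal{P}$, the probability of order $1$ at both is at most
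\[
\beta_P(1)\beta_Q(1)\,b_{n-2\deg P-2\deg Q}/b_n=(1+o(1))|P|^{-1}|Q|^{-1}.
\]
Thus $Y$ has mean $(1+o(1))Y_0$ and variance $o(Y_0^2)$. By Chebyshev's inequality, (T3) holds with probability $1-o(1)$. \qed
\end{proof}

\subsection{Completing the proofs}

\noindent{\it Proof of Theorems~\ref{thm:main} and~\ref{thm:ideal}:}
We first recall the standard calculation for Haar random matrices (cf.~\cite{FW}). The number of submodules of $R^r$ with quotient $A$ is $(1+o(1))|A|^r/|\Aut_R(A)|$ as $r\to\infty$. Each is free of rank $r$, and is the span of $r+u$ independent Haar random vectors with probability
\[
|A|^{-(r+u)}\prod_{i=u+1}^{r+u}(1-p^{-i}).
\]
So the cokernel of a Haar random $(r+u)\times r$ matrix over $R$ is isomorphic to $A$ with probability tending to $\mu_u(A)$.

Choose $k$ such that $\pi^{k-1}A=0$. A finitely generated $R$-module $A'$ is then isomorphic to $A$ if and only if $A'/\pi^kA'$ is. Since $m-s\to\infty$, Lemma~\ref{lem:matrix} shows that $\coker Z\cong A$ with probability $\mu_u(A)+o(1)$. By Lemma~\ref{lem:class} and~\S\ref{sec:types}, the proportion of characters of type $\tau$ for which $\pi\mathcal{C}\cong A$ is $\mu_u(A)+o(1)$, uniformly over typical $\tau$.

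By Lemma~\ref{lem:typical}, the remaining types are negligible, even if we prescribe that $\infty$ is ramified, inert or split. Summing over types with $u=0$ proves Theorem~\ref{thm:main}, and also its restriction to each of these three families. Summing with $u=1$ proves the split case of Theorem~\ref{thm:ideal}.

Finally, suppose that $K$ has typical type and that $\infty$ is ramified or inert. Then $\Cl(\mathcal{O}_K)$ is the quotient of $\Pic X$ by the unique place above $\infty$, and $\Cl(K)$ injects into it. The place above $P_0$ is fixed by $\sigma$ and has degree prime to $p$, so together with $\Cl(K)$ it generates $\Cl(\mathcal{O}_K)\otimes\Z_p$. Therefore
\[
(1-\sigma)\Cl(\mathcal{O}_K)[p^\infty]\cong(1-\sigma)\Cl(K)[p^\infty],
\]
and the other two cases of Theorem~\ref{thm:ideal} follow. \qed

%--------------------------------------

\section{Final Remarks and Open Problems}\label{sec:final}

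Together with genus theory, our theorems describe the Sylow $p$-subgroup of the class group of a random Artin-Schreier field. The proof gives somewhat more than we have stated, since the limiting law holds within each typical type separately. We end with some questions which it leaves unanswered.

\vspace{3mm}

\noindent{\bf Problem 1:} Replace $\PP^1$ by an arbitrary base curve. When $p$ divides its class number, the sequence~(\ref{eq:partial}) acquires a larger kernel and a non-trivial cokernel, so Lemma~\ref{lem:solve} must be modified.

\vspace{3mm}

\noindent{\bf Problem 2:} Fix the set $S$ and let the pole orders tend to infinity. Does $Z(\chi)$ become uniformly distributed? Proposition~\ref{prop:higher} averages over a ramified place, and so does not apply.

\vspace{3mm}

\noindent{\bf Problem 3:} Find the corresponding distributions for abelian $p$-extensions of $F$, and in particular for Artin-Schreier-Witt extensions.

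\vspace{3mm}

\noindent{\bf Problem 4:} Describe the Galois group of the $p$-class field tower of a random Artin-Schreier field.

\end{document}
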